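\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,textwidth=16cm,textheight=24cm,centering]{geometry}
\usepackage{enumitem}
\setlist[enumerate]{label=\textnormal{(\arabic*)},leftmargin=3em,itemsep=0pt}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathcal T}
\newcommand{\Mk}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\cost}{\operatorname{cost}}
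\newcommand{\AP}{\operatorname{AP}}

\title{\Large\bfseries Potential games for progressions in thick Cantor sets\\ and for lacunary distance graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The longest arithmetic progression in the middle-$\eps$ Cantor set is known to have length between constant multiples of $\eps^{-1}/\log(1/\eps)$ and $\eps^{-1}$. We prove that the true order is $\eps^{-1}$. More generally, every Cantor set of thickness $\tau$ contains a progression of length at least $c\tau$. We also show that the distance graph of a lacunary sequence of ratio $1+\eps$ has chromatic number at most $\eps^{-1}2^{O(\log^*(1/\eps))}$. This improves the bound $O(\eps^{-1}\log(1/\eps))$ of Peres and Schlag in a problem of Erd\H os. Both proofs use a potential game on a marked tree, with marks chosen by second moment estimates.

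\medskip
\noindent\emph{2020 Mathematics Subject Classification}: 28A80, 11B25, 05C15, 91A44.

\noindent\emph{Keywords}: potential game, thickness, arithmetic progressions, lacunary sequences, chromatic number.
\end{abstract}

\section{Introduction}

We begin with the family of middle-$\eps$ Cantor sets. For $0<\eps<1$, the set $M_\eps$ is obtained from $[0,1]$ by repeatedly removing from each remaining interval its open middle part of relative length $\eps$. These are the basic examples of thick sets in the sense of Newhouse \cite{New}. The \emph{thickness} of a Cantor set $K\subset\R$ is the largest $\tau\ge0$ such that
\begin{equation}\label{eq:thick}
\dist(G,G')\ge\tau\min\{|G|,|G'|\}
\end{equation}
whenever $G$ and $G'$ are distinct components of $\R\setminus K$, at least one of them bounded. The bounded components are the \emph{gaps} of $K$. The set $M_\eps$ has thickness $(1-\eps)/(2\eps)$.

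Let $\AP(K)$ be the supremum of the lengths of the nonconstant arithmetic progressions in $K$. We ask how large $\AP(K)$ must be in terms of the thickness. Our main result gives the exact order.

\begin{theoalph}\label{thm:A}
There is an absolute constant $c>0$ with the following property. Let $K\subset\R$ be a Cantor set of thickness at least $\tau$, let $1\le k\le c\tau$, and let $\Lambda\subset[0,1]$ be a set whose points are at least $1/k$ apart. Then $x+s\Lambda\subset K$ for some $x\in\R$ and $s>0$.
\end{theoalph}

In particular, $\AP(K)\ge c\tau$, and there is an absolute constant $c'>0$ such that
\begin{equation}\label{eq:middle}
\frac{c'}{\eps}\le\AP(M_\eps)\le\frac1\eps+1\qquad(0<\eps<1).
\end{equation}
The upper bound is elementary, and it shows that Theorem~\ref{thm:A} is optimal up to the value of $c$.

The method also applies to a coloring problem. For $S\subset\N$, let $\chi(S)$ be the chromatic number of the graph on $\Z$ with edges $\{a,a+n\}$, $n\in S$. Let $\log^*y$ be the number of times that $\log_2$ must be applied to $y$ to reach a value at most $1$.

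\begin{theoalph}\label{thm:B}
There is an absolute constant $C$ such that, for $0<\eps\le1/2$ and every set $S=\{n_1<n_2<\cdots\}\subset\N$ with $n_{j+1}\ge(1+\eps)n_j$ for all $j$,
\[
\chi(S)\le\frac{C^{\log^*(1/\eps)}}{\eps}.
\]
\end{theoalph}

Such a set may contain $1,2,\dots,\lfloor1/\eps\rfloor$, and then $\chi(S)>1/\eps$. Thus Theorem~\ref{thm:B} is optimal up to a factor that grows more slowly than every iterated logarithm. We do not decide whether this factor can be removed.

The problem of estimating $\AP(M_\eps)$ was studied by Broderick, Fishman and Simmons \cite{BFS}. Using a quantitative form of the potential game of Fishman, Simmons and Urba\'nski \cite{FSU}, they placed it between constant multiples of $\eps^{-1}/\log(1/\eps)$ and $\eps^{-1}$ for small $\eps$; see also Chaika \cite{Cha}. Yavicoli \cite{Yav} proved that a set of large thickness $\tau$ contains a homothetic copy of every set with at most $c\tau/\log\tau$ points. Her theorem needs no separation of the points, so Theorem~\ref{thm:A} improves it only for separated patterns. Erd\H os asked whether $\chi(S)$ is finite for lacunary $S$. Katznelson \cite{Kat} proved that it is; see also \cite{RTV}. Peres and Schlag \cite{PS} obtained the bound $O(\eps^{-1}\log(1/\eps))$ by finding $y$ with $\dist(ny,\Z)\ge c\eps/\log(1/\eps)$ for all $n\in S$. We do not improve this Diophantine estimate. To our knowledge, these were the best previous bounds in the two problems.

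Our use of the potential game resembles the marked tree argument of Ji \cite[Proposition~2.7]{Ji}, which builds on work of Wu; see \cite{Wu}. There, the separation of intervals of comparable length bounds the number of obstacles near Bob's ball, and the potential game turns this count into avoidance. Ji applies the game first to an auxiliary set, on which return times become bounded, and only then to the actual targets. We work in the plane of parameters of a progression, where each gap produces about $k$ strips. Separation now gives a count at only one scale, far above the width of the strips. Alice therefore deletes auxiliary sets, namely the squares where the strips are crowded. This carries the count down through a sequence of scales, until it is bounded and she can delete the strips themselves.

Several ideas are borrowed. Crowded squares are shown to be rare by the near orthogonality of differences of strip functions. This is Roth's device from the Heilbronn problem \cite{Roth}, and is closely related to the high--low method of Guth, Solomon and Wang \cite{GSW}. Auxiliary deletions at many depths are familiar from Diophantine approximation; see \cite{BNY}. In Theorem~\ref{thm:B}, the use of two frequencies to obtain a good second moment goes back to Gallagher \cite{Gal}, and the iteration resembles that of Leighton, Maggs and Rao \cite{LMR}. The proofs below are self-contained.

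The paper has four further sections. Section~\ref{sec:game} introduces the game and states an avoidance criterion for separated strips. Section~\ref{sec:regular} proves the counting estimates and deduces the criterion. Theorem~\ref{thm:A} is proved in Section~\ref{sec:A}, and Theorem~\ref{thm:B} in Section~\ref{sec:B}. Throughout, $C$ denotes absolute constants, which may change from line to line.

\section{Avoidance on the dyadic tree}\label{sec:game}

\subsection{The game}

Let $\T_n$ be the set of closed dyadic subsquares of $U=[0,1]^2$ of side $2^{-n}$. The union $\T=\bigcup_{n\ge0}\T_n$ is a tree under inclusion, and the squares of $\T_n$ have \emph{depth} $n$. We write $|Q|$ for the side of a square $Q$, and $|p|$ for the maximum norm of $p\in\R^2$. The \emph{corner} of a square is its lower left vertex.

\begin{defi}[Marking]
Fix $0<\kappa\le1$. A \emph{marking} assigns to each $Q\in\T$ a set $\Mk(Q)$ of proper descendants of $Q$. Its \emph{cost} at $Q$ is
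\[
\cost(Q)=\sum_{R\in\Mk(Q)}\bigl(|R|/|Q|\bigr)^{2-\kappa}.
\]
\end{defi}

A marking is a strategy for Alice in a dyadic potential game: Bob moves from a square to one of its children, and Alice answers $Q$ by deleting $\Mk(Q)$. Marking a proportion $\varphi$ of the descendants lying $d$ levels below $Q$ costs
\begin{equation}\label{eq:cost}
\varphi\,4^d\,2^{-(2-\kappa)d}=\varphi\,2^{\kappa d}.
\end{equation}

The next lemma is a standard use of the Erd\H os--Selfridge potential \cite{ES}; compare \cite{BV,BFS}.

\begin{lemm}\label{lem:branch}
If $\cost(Q)\le2^\kappa-1$ for all $Q\in\T$, then there is a branch $Q_0\supset Q_1\supset\cdots$, with $Q_n\in\T_n$, such that $Q_n\notin\Mk(Q_i)$ whenever $i<n$.
\end{lemm}

\begin{proof}
We choose the squares inductively so that
\[
\Phi_n:=\sum_{i<n}\ \sum_{R\in\Mk(Q_i),\ R\subset Q_n}\bigl(|R|/|Q_n|\bigr)^{2-\kappa}<1.
\]
This inequality excludes $Q_n\in\Mk(Q_i)$. It holds for $Q_0=U$, since $\Phi_0=0$. If $\Phi_n<1$, then each $R$ in the sum lies in exactly one child of $Q_n$. The four possible values of $\Phi_{n+1}$ therefore add up to
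\[
2^{2-\kappa}\bigl(\Phi_n+\cost(Q_n)\bigr)<4,
\]
so one of them is less than $1$.
\end{proof}

\subsection{Separated strips}

A point $(\lambda,b)\in[0,1]\times\R$ represents the line $x+\lambda t=b$ in the $(x,t)$-plane. Put $\Omega=[0,1]\times[-1,3]$. For $X\subset[0,1]\times\R$ and a square $R\in\T$ with corner $(u,v)$ and side $r$, define
\[
X_R=\Bigl\{\Bigl(\lambda,\frac{b-u-\lambda v}{r}\Bigr):(\lambda,b)\in X\Bigr\}\cap\Omega.
\]
Thus $X_R$ records the lines passing near $R$, in coordinates that turn $R$ into $U$. A point of $X$ \emph{survives} in $R$ if its image lies in $\Omega$. We use three elementary facts.

\begin{enumerate}[label=\textnormal{(F\arabic*)}]
\item If $Q'$ is the image of $R$ under the positive homothety from $U$ onto $Q\in\T$, then $X_{Q'}=(X_Q)_R$. Indeed, the coordinate changes compose, and $b'\in[-1,3]$ implies $u+\lambda v+rb'\in[-r,2+r]\subset[-1,3]$.
\item For fixed $r$ and $v$, a point $(\lambda,b)$ survives in at most five squares, since $u$ must be a multiple of $r$ in an interval of length $4r$.
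\item If $R\in\T_m$ meets the strip $\{|x+\lambda t-b|\le2^{-m}\}$, then $(\lambda,b)$ survives in $R$.
\end{enumerate}

A set is \emph{$\rho$-separated} if $|p-p'|\ge\rho$ for any two of its points $p\ne p'$. The following criterion plays the role of \cite[Proposition~2.7]{Ji}.

\begin{prop}\label{prop:strips}
There is an absolute constant $\Delta\ge1$ with the following property. Let $X^m\subset[0,1]\times\R$ for $m\ge0$. Suppose that, whenever $X^m\ne\varnothing$, there is an integer $n\ge0$ such that
\[
L:=2^{m-n}\ge\Delta\quad\text{and}\quad X^m_Q\text{ is }\sqrt{\Delta/L}\text{-separated for every }Q\in\T_n.
\]
Then some $(x,t)\in U$ satisfies $|x+\lambda t-b|>2^{-m}$ for all $m\ge0$ and all $(\lambda,b)\in X^m$.
\end{prop}

\begin{rema}
The point is that $L$ may be arbitrarily large. The hypothesis forces the strips of each width to cover an area $O(1/\Delta)$, but this alone would not suffice. By \cite{Myk}, there is a set of $O(2^\ell/\ell)$ binary words of length $\ell$ such that every infinite binary sequence contains one of them. Hence $U$ can be covered by vertical strips in such a way that those of each dyadic width cover an area $O(1/\ell)$.
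\end{rema}

\section{Regular configurations}\label{sec:regular}

Separation is not preserved when we pass to a smaller square. We replace it by a weaker property which is preserved for most squares. Fix $0<A\le1$; its value will be chosen in Section~\ref{sec:criterion}. The constants $C$ do not depend on $A$.

\subsection{Density and energy}

For a finite set $X\subset\Omega$ and $\rho>0$, put
\[
E(X,\rho)=\sum_{\substack{p,p'\in X\\0<|p-p'|\le\rho}}|p-p'|^{-3/2}.
\]

\begin{defi}[Regular set]
Let $L\ge1$ and $\sigma=L^{-1/12}$. A finite set $X\subset\Omega$ is \emph{$L$-regular} if
\begin{align}
\#(X\cap P)&\le L\bigl(A\area(P)+\sigma\bigr)\quad\text{for every compact convex }P\subset\R^2,\label{eq:R1}\\
E(X,\sigma^{1/2})&\le L^2\sigma^{1/8}.\label{eq:R2}
\end{align}
\end{defi}

Every $L$-regular set satisfies
\begin{equation}\label{eq:conseq}
\#X\le L(4A+\sigma)\le5L,\qquad E(X,\rho)\le CL^2(\sigma^{1/8}+\rho^{1/2})\quad(\rho>0).
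\end{equation}
The first bound is \eqref{eq:R1} for $P=\Omega$. For the second, a ball of radius $y\ge\sigma^{1/2}$ contains at most $5Ly^2$ points of $X$. The pairs with $y/2<|p-p'|\le y$ thus contribute at most $CL^2y^{1/2}$. We sum over the values $y=2^{-j}\rho\ge\sigma^{1/2}$, $j\ge0$, and use \eqref{eq:R2} for the remaining pairs.

We also note that, for a compact convex $P\subset\Omega$ and $0<y\le1/2$,
\begin{equation}\label{eq:steiner}
\area\bigl(P+[-y,y]^2\bigr)\le\area(P)+10y+4y^2\le\area(P)+12y,
\end{equation}
since the coordinate projections of $P$ have lengths at most $1$ and $4$.

\begin{lemm}\label{lem:start}
If $\Delta$ is large enough in terms of $A$, and $L\ge\Delta$, then every $\sqrt{\Delta/L}$-separated set $X\subset\Omega$ is $L$-regular.
\end{lemm}

\begin{proof}
Put $\rho=\sqrt{\Delta/L}\le1$. The squares of side $\rho$ centered at the points of $X$ have disjoint interiors. Applying \eqref{eq:steiner} to $P\cap\Omega$ gives
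\[
\#(X\cap P)\le\rho^{-2}\bigl(\area(P)+6\rho\bigr)=\frac L\Delta\area(P)+6\sqrt{L/\Delta}.
\]
This implies \eqref{eq:R1} if $\Delta\ge\max\{1/A,36\}$. It also gives $\#X\le10\rho^{-2}$. A ball of radius $y\ge\rho$ contains at most $9y^2\rho^{-2}$ points of $X$. Summing over dyadic distances, we obtain
\[
E(X,\sigma^{1/2})\le C\rho^{-4}\sigma^{1/4}\le C\Delta^{-2}L^2\sigma^{1/8},
\]
which gives \eqref{eq:R2} for large $\Delta$.
\end{proof}

\subsection{Pairs of lines}

For distinct points $p=(\lambda,b)$ and $p'=(\lambda',b')$, write
\[
\delta=|p-p'|,\qquad\theta=|\lambda-\lambda'|,\qquad y(v)=b-b'-(\lambda-\lambda')v.
\]
Thus $y(v)$ is the signed horizontal distance between the two lines at height $v$. According as $|b-b'|\ge2\theta$ or not, we have
\begin{equation}\label{eq:dich}
|y(v)|\ge\delta/2\ \text{ for all }v\in[0,1],\qquad\text{or}\qquad\theta\ge\delta/2.
\end{equation}

\begin{lemm}\label{lem:energy}
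For every finite $X\subset\Omega$, every $j\ge0$ and every $\rho>0$,
\[
\sum_{R\in\T_j}E(X_R,\rho)\le C\,E(X,2\rho).
\]
\end{lemm}

\begin{proof}
Put $r=2^{-j}$ and fix distinct $p,p'\in X$. In a square with corner $(u,v)$, their images are at distance
\[
\delta_v=\max\{\theta,|y(v)|/r\}.
\]
If $\delta_v\le\rho$, then $\theta\le\rho$ and $|b-b'|\le|y(v)|+\theta\le2\rho$. So only pairs with $\delta\le2\rho$ contribute. By (F2), it is enough to show that $\sum_v\delta_v^{-3/2}\le C\delta^{-3/2}$, where $v$ runs over $r\Z\cap[0,1)$.

In the first case of \eqref{eq:dich}, the sum is at most $r^{-1}(2r/\delta)^{3/2}\le C\delta^{-3/2}$. In the second case, the numbers $y(v)/r$ form an arithmetic progression of step $\theta$. The sum is then at most
\[
2\theta^{-3/2}\Bigl(1+\sum_{i\ge1}i^{-3/2}\Bigr)\le C\delta^{-3/2}.\qedhere
\]
\end{proof}

The next lemma compares the density of the lines at two resolutions.

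\begin{lemm}\label{lem:L2}
Let $X$ be $L$-regular and let $Y\subset X$. For $h>0$, put
\[
F_h(u,v)=h^{-1}\,\#\{(\lambda,b)\in Y:0\le b-u-\lambda v\le h\}.
\]
If $H=\sigma^{1/2}$ and $0<h\le H$, then
\[
\int_0^1\!\!\int_\R(F_h-F_H)^2\,du\,dv\le C\Bigl(\frac Lh+L^2\sigma^{1/6}\Bigr).
\]
\end{lemm}

\begin{proof}
Set
\[
\psi=h^{-1}\mathbf 1_{[0,h]}-H^{-1}\mathbf 1_{[0,H]},\qquad\Psi(y)=\int_\R\psi(w+y)\psi(w)\,dw.
\]
The function $\Psi$ is supported in $[-H,H]$, has integral zero, and satisfies $\int|\Psi|\le4$. Expanding $\psi$ writes $\Psi$ as a sum of four terms. Each is bounded by $1/h'$ in absolute value and supported in $[-h',h']$, for some $h'\in\{h,H\}$. Hence $|\Psi(y)|\le4/\max\{h,|y|\}$.

The integral to be estimated equals $\sum_{p,p'\in Y}J(p,p')$, where $J(p,p)=\Psi(0)$ and
\[
J(p,p')=\int_0^1\Psi(y(v))\,dv\qquad(p\ne p').
\]
The diagonal contributes at most $20L/h$. For $p\ne p'$ we have
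\begin{equation}\label{eq:J}
|J(p,p')|\le8/\delta.
\end{equation}
This follows from $|\Psi(y)|\le4/|y|$ in the first case of \eqref{eq:dich}, and from $\int|\Psi|\le4$ in the second. By \eqref{eq:conseq}, the pairs with $0<\delta\le\sigma^{1/3}$ contribute at most
\[
8\sigma^{1/6}E(X,\sigma^{1/3})\le CL^2\sigma^{1/6}.
\]

Next, $J(p,p')=0$ whenever $|y(0)|>H$ and $|y(1)|>H$. Indeed, the affine function $y$ then either misses the support of $\Psi$ or sweeps across all of it. For fixed $p$, each of the conditions $|y(0)|\le H$ and $|y(1)|\le H$ confines $p'$ to a parallelogram of area $2H$. By \eqref{eq:R1}, such a parallelogram contains at most $3LH$ points of $X$. So at most $30L^2H$ pairs have $J(p,p')\ne0$. By \eqref{eq:J}, those with $\delta>\sigma^{1/3}$ contribute at most $240L^2H\sigma^{-1/3}=240L^2\sigma^{1/6}$.
\end{proof}

\subsection{Persistence of regularity}

The main counting estimate is the following. The density $A$ is the same in the hypothesis and in the conclusion, so the estimate can be applied any number of times.

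\begin{prop}\label{prop:persist}
Let $d,d'$ be integers with $12\le d'\le d/66$, and let $X$ be $2^d$-regular. Then the proportion of squares $R\in\T_{d-d'}$ for which $X_R$ is not $2^{d'}$-regular is at most $C2^{-d'/96}$.
\end{prop}

\begin{proof}
Put
\[
L=2^d,\quad L'=2^{d'},\quad r=L'/L,\quad\sigma=L^{-1/12},\quad\eta=(L')^{-1/12}.
\]
Then $\eta\le1/2$ and $\sigma\le\eta^{66}$. There are $r^{-2}$ squares $R$, and we must bound the proportion of exceptional ones by $C\eta^{1/8}$.

We first treat the energy. By Lemma~\ref{lem:energy} and \eqref{eq:conseq}, the average of $E(X_R,\eta^{1/2})$ over $R$ is at most
\[
Cr^2L^2(\sigma^{1/8}+\eta^{1/4})\le C(L')^2\eta^{1/4}.
\]
By Markov's inequality, $E(X_R,\eta^{1/2})>(L')^2\eta^{1/8}$ for a proportion at most $C\eta^{1/8}$ of the squares.

We turn to the density. Put $\omega=1/\lceil36/\eta\rceil$, so that $\eta/37\le\omega\le\eta/36$. Divide $\Omega$ into $4\omega^{-2}$ closed square cells of side $\omega$. Suppose that every cell $\Pi$ satisfies
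\begin{equation}\label{eq:cell}
\#(X_R\cap\Pi)\le L'\omega^2(A+6\omega).
\end{equation}
By \eqref{eq:steiner}, the cells meeting a compact convex set $P$ have total area at most $\min\{4,\area(P)+12\omega\}$. Therefore
\[
\#(X_R\cap P)\le L'\bigl(A\area(P)+36\omega\bigr)\le L'\bigl(A\area(P)+\eta\bigr),
\]
which is the required density bound. It remains to see how often \eqref{eq:cell} fails.

Fix a cell $\Pi=I\times[\beta,\beta+\omega]$. We apply Lemma~\ref{lem:L2} with
\[
Y=X\cap(I\times\R),\qquad h=r\omega(1+2\omega),\qquad H=\sigma^{1/2}.
\]
Here $h\le r\le L^{-1/2}\le H$ and $H\le\eta^{33}\le\omega^2$. The points counted by $F_H(u,v)$ lie in a parallelogram of area $\omega H$. So \eqref{eq:R1} gives, for all $(u,v)$,
\begin{equation}\label{eq:coarse}
F_H(u,v)\le L(A\omega+H)\le L\omega(A+\omega).
\end{equation}

Suppose that \eqref{eq:cell} fails for the square $R$ with corner $(u_0,v_0)$. Then more than $L'\omega^2(A+6\omega)$ points of $Y$ satisfy
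\[
0\le b-u_0-\lambda v_0-r\beta\le r\omega.
\]
All these points satisfy $0\le b-u-\lambda v\le h$ whenever $(u,v)$ belongs to
\[
R^*=(u_0+r\beta,v_0)+[-2r\omega^2,-r\omega^2]\times[0,r\omega^2].
\]
Hence, on $R^*$,
\[
F_h>L\omega\,\frac{A+6\omega}{1+2\omega}\ge L\omega(A+2\omega),
\]
and so $F_h-F_H>L\omega^2$ by \eqref{eq:coarse}. The squares $R^*$ are pairwise disjoint, lie in $\R\times[0,1]$, and have area $r^2\omega^4$. If $N$ squares violate \eqref{eq:cell} for this cell, then Lemma~\ref{lem:L2} yields
\[
Nr^2\omega^4\cdot L^2\omega^4\le CL^2\Bigl(\frac1{L'\omega}+\sigma^{1/6}\Bigr)\le CL^2\eta^{11}.
\]
Thus $Nr^2\le C\eta^3$. Summing over the $4\omega^{-2}$ cells, we find that \eqref{eq:cell} fails for some cell in a proportion at most $C\eta$ of the squares. Together with the energy estimate, this proves the proposition.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:strips}}\label{sec:criterion}

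\begin{proof}
Let $\kappa=10^{-4}$, let $D\ge12$ be an integer to be chosen, and set $A=2^{-6D}$. We define a marking. Given $Q\in\T_n$, consider every $d\ge D$ such that $X^m_Q$ is $2^d$-regular, where $m=n+d$.
\begin{enumerate}
\item If $d\ge66D$, put $d'=\lfloor d/66\rfloor\ge D$. Mark the descendants $Q'$ of $Q$ of depth $m-d'$ for which $X^m_{Q'}$ is not $2^{d'}$-regular.
\item If $d<66D$, mark the descendants $Q'$ of $Q$ of depth $m$ for which $X^m_{Q'}\ne\varnothing$.
\end{enumerate}

By (F1), Proposition~\ref{prop:persist} and \eqref{eq:cost}, the marks in case (1) cost at most
\[
C2^{-d'/96}2^{\kappa d}\le C2^{-\kappa d/2},
\]
because $1/(66\cdot96)>3\kappa/2$. In case (2), put $L=2^d$ and $\sigma=2^{-d/12}$. Then $A\le\sigma$, so $\#X^m_Q\le5L\sigma$ by \eqref{eq:conseq}. By (F1) and (F2), each of these points survives in at most $5L$ of the $L^2$ descendants of depth $m$. The marks therefore cost at most $25\sigma2^{\kappa d}\le25\cdot2^{-\kappa d/2}$. Altogether,
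\[
\cost(Q)\le C\sum_{d\ge D}2^{-\kappa d/2}.
\]
The constant $C$ does not depend on $A$ or $D$. We can thus fix $D$ so that $\cost(Q)\le2^\kappa-1$ for all $Q$. This fixes $A$, and we then choose $\Delta\ge2^D$ as in Lemma~\ref{lem:start}.

Let $(Q_n)$ be the branch given by Lemma~\ref{lem:branch}, and let $(x,t)$ be the common point of its squares. Fix $m$ with $X^m\ne\varnothing$. By the hypothesis and Lemma~\ref{lem:start}, there is $d\in[D,m]$ such that $X^m_{Q_{m-d}}$ is $2^d$-regular. Take the least such $d$. If $d\ge66D$, then rule (1) shows that $\lfloor d/66\rfloor$ has the same property, a contradiction. Hence $d<66D$, and rule (2) gives $X^m_{Q_m}=\varnothing$. By (F3), $|x+\lambda t-b|>2^{-m}$ for every $(\lambda,b)\in X^m$.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

\subsection{The strips of a Cantor set}

Let $\Delta$ be given by Proposition~\ref{prop:strips}, and put $c=1/(18\Delta)$. Let $K,\tau,k,\Lambda$ be as in Theorem~\ref{thm:A}. We rescale so that the convex hull of $K$ is $[0,3]$. By \eqref{eq:thick}, every gap $G$ satisfies $|G|\le3/\tau<1$.

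Let $z_G$ be the midpoint of $G$. For $m\ge0$, define
\[
X^m=\{(\lambda,z_G-\lambda):\lambda\in\Lambda,\ G\text{ a gap with }2^{-m}<|G|\le2^{1-m}\}.
\]

\begin{lemm}\label{lem:sep}
The sets $X^m$ satisfy the hypothesis of Proposition~\ref{prop:strips}.
\end{lemm}

\begin{proof}
Fix $m$ with $X^m\ne\varnothing$, and put $g=\tau2^{-m}$. Then $g<3$. By \eqref{eq:thick}, the midpoints of distinct gaps occurring in $X^m$ are at least $g$ apart.

Let $Q\in\T$ have corner $(u,v)$ and side $q$. Consider distinct points $(\lambda,b)$ and $(\lambda',b')$ of $X^m_Q$, coming from gaps $G$ and $G'$, and let $\delta$ be their distance. By definition,
\[
z_G-z_{G'}=q(b-b')+(1+v)(\lambda-\lambda').
\]
If $\lambda\ne\lambda'$, then $\delta\ge1/k$; if $\lambda=\lambda'$, then $\delta\ge g/q$. Likewise, if $G\ne G'$, then $3\delta\ge g$; if $G=G'$, then $\delta\ge1/(kq)$. Thus we always have both
\begin{equation}\label{eq:two}
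\delta\ge\min\Bigl\{\frac1k,\frac gq\Bigr\}\qquad\text{and}\qquad\delta\ge\min\Bigl\{\frac g3,\frac1{kq}\Bigr\}.
\end{equation}

We now choose $q=2^{-n}\le1$, and put $L=2^{m-n}=\tau q/g$. If $kg\le1$, take $q\in(kg/2,kg]$ and $\rho=1/k$. If $kg>1$, take $q\in(1/(2kg),1/(kg)]$ and $\rho=g/3$. In either case $\rho\le1$, and \eqref{eq:two} shows that $X^m_Q$ is $\rho$-separated for all $Q\in\T_n$. Moreover, $L\rho^2>\tau/(2k)$ in the first case and $L\rho^2>\tau/(18k)$ in the second. Since $k\le c\tau$, we get $L\rho^2\ge\Delta$. Hence $L\ge\Delta$ and $\rho\ge\sqrt{\Delta/L}$.
\end{proof}

\subsection{Patterns and progressions}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
By Lemma~\ref{lem:sep}, Proposition~\ref{prop:strips} provides a point $(x,t)\in U$. Put $s=1+t$, and let $\lambda\in\Lambda$. Then $x+s\lambda\in[0,3]$. For every gap $G$ with $2^{-m}<|G|\le2^{1-m}$,
\[
|x+s\lambda-z_G|=|x+\lambda t-(z_G-\lambda)|>2^{-m}\ge|G|/2.
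\]
So $x+s\lambda$ lies in no gap, and therefore belongs to $K$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:middle}]
If $c\tau\ge1$, apply Theorem~\ref{thm:A} with $k=\lfloor c\tau\rfloor$ and $\Lambda=\{0,1/k,\dots,1\}$. This gives $\AP(K)\ge c\tau$, an inequality which is trivial if $c\tau<1$. For $\eps\le1/2$, the thickness of $M_\eps$ is at least $1/(4\eps)$. For $\eps>1/2$, we have $\AP(M_\eps)\ge2>1/\eps$. The lower bound follows with $c'=c/4$.

For the upper bound, which is known \cite{BFS}, take a progression with $N\ge2$ terms in $M_\eps$. Let $J$ be the smallest interval of the construction that contains it. The progression has terms on both sides of the middle gap of $J$, so its step is at least $\eps|J|$. Thus $(N-1)\eps\le1$.
\end{proof}

\section{Proof of Theorem B}\label{sec:B}

This section uses Lemma~\ref{lem:branch} but is independent of Sections~\ref{sec:regular} and~\ref{sec:A}. Write $\|y\|=\dist(y,\Z)$ and $e(y)=\exp(2\pi\sqrt{-1}\,y)$. For $S\subset\N$ and $i\ge0$, put $S_i=S\cap[2^i,2^{i+1})$.

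\subsection{Spread sets}

\begin{defi}[Spread set]\label{def:spread}
Let $B\ge2$ be a power of two. A set $S\subset\N$ is \emph{$B$-spread at level $i$} if
\begin{enumerate}
\item when $[2^i,2^{i+1})$ is divided into $B$ equal half-open intervals, each contains at most $B^2$ elements of $S$;
\item distinct elements of $S_i$ differ by at least $2^iB^{-7}$.
\end{enumerate}
It is \emph{$B$-spread} if this holds at every level $i\ge0$. In that case $\#S_i\le B^3$ for all $i$.
\end{defi}

The theorem follows by iterating the next proposition.

\begin{prop}\label{prop:reduce}
There is an absolute constant $B_0$ with the following property. Let $B\ge B_0$ be a power of two, and let $b$ be the power of two with $(\log_2B)^4\le b<2(\log_2B)^4$. Then every $B$-spread set $S$ has a $b$-spread subset $S'$ such that
\[
\frac{\chi(S)}{B^3}\le400\,\frac{\chi(S')}{b^3}.
\]
\end{prop}

Until the end of its proof, we fix $S$, $B$ and $b$, with $B$ so large that $b^7\le B$. Put
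\[
H=\lceil4(B/b)^{3/2}\rceil,\qquad\ell=15\log_2B,
\]
so that $16(B/b)^3\le H^2\le25(B/b)^3$. Consider the normalized Fej\'er kernel
\[
f(y)=H^{-2}\Bigl|\sum_{j=0}^{H-1}e(jy)\Bigr|^2.
\]
It is nonnegative, and $f(y)\ge4/\pi^2>2/5$ when $\|y\|\le1/(2H)$. For $n\in S$ and $z=(x,t)\in U$, define
\[
w_n(z)=f(nx)f(nt)=\sum_{h\in\Z^2,\ |h|<H}c_h\,e(nh\cdot z),\qquad\widetilde w_n=w_n-H^{-2}.
\]
The coefficients satisfy $0\le c_h\le c_0=H^{-2}$.

\subsection{Second moment estimates}

Fix $i\ge0$ and a square $Q\in\T$ of depth $\max\{i-\ell,0\}$. Let $\langle\cdot\rangle$ denote the average over $Q$. Call $n,n'\in S_i$ \emph{close} if $0<|n-n'|<2^ib^{-7}$. Divide $[2^i,2^{i+1})$ into $b$ equal half-open intervals $J$, and set
\[
W_J=\sum_{n\in S\cap J}\widetilde w_n,\qquad V=\sum_{n,n'\in S_i\text{ close}}w_nw_{n'}.
\]

\begin{lemm}\label{lem:moments}
We have $\langle W_J^2\rangle\le Cb^2\log B$ for each $J$, and $\langle V\rangle\le C/b$.
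\end{lemm}

\begin{proof}
For $n,n'\in S_i$, expand
\[
\langle w_nw_{n'}\rangle=\sum_{h,h'}c_hc_{h'}\bigl\langle e\bigl((nh-n'h')\cdot z\bigr)\bigr\rangle.
\]
The same sum, restricted to $h\ne0$ and $h'\ne0$, gives $\langle\widetilde w_n\widetilde w_{n'}\rangle$. Call $(h,h')$ \emph{resonant} if $|nh-n'h'|\le2^iB^{-8}$.

For a nonresonant pair, the average of the exponential vanishes if $Q=U$. Otherwise $|Q|=2^{-i}B^{15}$, and the average has modulus at most $(|Q|\,|nh-n'h'|)^{-1}\le B^{-7}$. There are at most $(2H)^4$ pairs, so the nonresonant ones contribute at most $16B^{-7}$ in absolute value.

Let $(h,h')\ne(0,0)$ be resonant. Then both vectors are nonzero, and
\[
n|\det(h,h')|=|\det(nh-n'h',h')|\le2H\cdot2^iB^{-8}<n.
\]
Hence $\det(h,h')=0$. Write $h=ag$ and $h'=a'g$, with $g\in\Z^2$ primitive and $a\ge1$. Then
\begin{equation}\label{eq:res}
|an-a'n'|\le2^iB^{-8},
\end{equation}
which forces $a'\ge1$. Given $a,a'\le H$, there are at most $9H^2/\max\{a,a'\}^2$ choices of $g$. Let $\Gamma(n,n')$ be the sum of $\max\{a,a'\}^{-2}$ over all $1\le a,a'\le H$ satisfying \eqref{eq:res}. We have shown that
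\begin{equation}\label{eq:cov}
\max\bigl\{\langle\widetilde w_n\widetilde w_{n'}\rangle,\ \langle w_nw_{n'}\rangle-H^{-4}\bigr\}\le9H^{-2}\Gamma(n,n')+16B^{-7}.
\end{equation}

For fixed $n,a,a'$, at most one $n'\in S_i$ satisfies \eqref{eq:res}, by Definition~\ref{def:spread}(2). Therefore
\[
\sum_{n'\in S_i}\Gamma(n,n')\le\sum_{1\le a,a'\le H}\max\{a,a'\}^{-2}\le C\log B.
\]
Also $\#(S\cap J)\le B^3/b$, and so
\begin{equation}\label{eq:mean}
H^{-2}\#(S\cap J)\le b^2/16.
\end{equation}
Summing \eqref{eq:cov} over $n,n'\in S\cap J$ gives the first assertion.

Now let $n,n'$ be close and satisfy \eqref{eq:res}. Then $a\ne a'$ by Definition~\ref{def:spread}(2). From $n|a-a'|\le|an-a'n'|+a'|n-n'|$ we get
\[
1\le|a-a'|\le B^{-8}+a'b^{-7}\le2a'b^{-7}.
\]
For each $a'$, this leaves at most $4a'b^{-7}$ values of $a$. Hence
\[
\sum_{n'\text{ close to }n}\Gamma(n,n')\le Cb^{-7}\log B.
\]
By Definition~\ref{def:spread}(1), each $n$ is close to at most $(2Bb^{-7}+2)B^2\le4B^3b^{-7}$ elements. Summing \eqref{eq:cov} over close pairs, we obtain
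\[
\langle V\rangle\le4B^6b^{-7}H^{-4}+CB^3H^{-2}b^{-7}\log B+16B^{-1}\le C/b.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
For $z=(x,t)\in U$, put
\[
S(z)=\{n\in S:\|nx\|\le1/(4H)\text{ and }\|nt\|\le1/(4H)\}.
\]
Call $z$ \emph{$i$-crowded} if $S(z)$ is not $b$-spread at level $i$. For each $i\ge0$ and each $Q$ of depth $\max\{i-\ell,0\}$, place in $\Mk(Q)$ all descendants of $Q$ of depth $i+\ell$ that contain an $i$-crowded point.

Let $R$ be such a descendant, and let $z\in R$ be $i$-crowded. For $n\in S_i$, the quantities $nx$ and $nt$ vary over $R$ by at most $2^{1-\ell}\le1/(4H)$. Thus $w_n\ge4/25$ on $R$ for every $n\in S(z)\cap S_i$. If $S(z)$ has more than $b^2$ elements in some interval $J$, then by \eqref{eq:mean},
\[
W_J\ge\tfrac4{25}b^2-\tfrac1{16}b^2>\tfrac1{11}b^2\quad\text{on }R.
\]
Otherwise $S(z)$ contains a close pair, and $V\ge(4/25)^2$ on $R$. By Lemma~\ref{lem:moments} and Markov's inequality, the proportion of descendants marked for this $i$ is at most
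\[
b\cdot\frac{Cb^2\log B}{b^4}+\frac Cb\le\frac{C\log B}b.
\]

Take $\kappa=1/\ell$. The marked squares lie at most $2\ell$ levels below $Q$, and each $Q$ serves at most $\ell+1$ values of $i$. By \eqref{eq:cost}, if $B_0$ is large enough,
\[
\cost(Q)\le\frac{C(\log B)^2}b\le\frac C{\ell^2}\le\frac{\log2}\ell\le2^\kappa-1.
\]
Let $z=(x,t)$ be the limit point of the branch given by Lemma~\ref{lem:branch}. It is not $i$-crowded for any $i$, so $S'=S(z)$ is $b$-spread.

Take a proper coloring $\gamma$ of the graph of $S'$, and give $a\in\Z$ the color
\[
\bigl(\lfloor4H\{ax\}\rfloor,\ \lfloor4H\{at\}\rfloor,\ \gamma(a)\bigr),
\]
where $\{\cdot\}$ is the fractional part. If $n\in S$ and the first two coordinates agree for $a$ and $a+n$, then $n\in S'$, and the third coordinates differ. Hence
\[
\chi(S)\le16H^2\chi(S')\le400(B/b)^3\chi(S').\qedhere
\]
\end{proof}

\subsection{The iteration}

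\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $\phi(y)=2(\log_2y)^4$. We enlarge $B_0$ so that it is an integer, and so that $\phi(y)<y$ and $\phi(\phi(y))\le\log_2y$ for all $y\ge B_0$.

We first bound $\chi$ for $B$-spread sets with $B<B_0$, by the elementary argument in \cite{Kat}. Sorting the levels modulo $3$, we write such a set as a union of at most $3B_0^3$ sequences $(m_j)$ with $m_{j+1}\ge4m_j$. Each component of $\{y:\|m_jy\|\ge1/4\}$ has length $1/(2m_j)\ge2/m_{j+1}$, so it contains a component of the next such set. Thus some $y$ satisfies $\|m_jy\|\ge1/4$ for all $j$, and $a\mapsto\lfloor4\{ay\}\rfloor$ properly colors the graph of $(m_j)$. The product of these colorings uses at most $\chi_0=4^{3B_0^3}$ colors.

Now let $S$ be as in the theorem, and let $B$ be the least power of two with $B^3\ge1/\eps$. Then $B^3<8/\eps$. Distinct elements of $S_i$ differ by at least $\eps2^i\ge2^iB^{-3}$, so $S$ is $B$-spread. Apply Proposition~\ref{prop:reduce} repeatedly, until the parameter falls below $B_0$. Any two consecutive steps replace a parameter $y$ by one that is at most $\log_2y$. There are therefore at most $2\log^*B+1$ steps, and
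\[
\chi(S)\le400^{2\log^*B+1}\chi_0B^3.
\]
Since $\log^*B\le\log^*(1/\eps)+1$ and $\log^*(1/\eps)\ge1$, the right side is at most $C^{\log^*(1/\eps)}/\eps$.
\end{proof}

\subsection*{AI Declaration}
This paper, including its proofs, was produced by an AI system. It has not been refereed or formally verified.

\end{document}
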